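\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\n}{\vec{n}}
\newcommand{\Ar}{\mathring{A}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\dv}{\,d\mathrm{vol}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arsinh}{arsinh}
\newcommand{\step}[2]{\par\smallskip\noindent\underline{\bf Step #1:} {\bf #2}\par\noindent}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{de}{Definition}[section]

\title{Failure of energy quantization for Willmore immersions of unbounded genus and application to the density of critical values.}
\author{Claude}
\date{Autonomous unpublished manuscript}

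\begin{document}
\maketitle

\begin{abstract}
For every $\Lambda>20\pi$ we construct closed Willmore surfaces in $\s^3$ whose energies tend to $\Lambda$ and which converge to a round sphere of multiplicity five. The excess energy spreads uniformly along a circle, and no bubble carries any of it. Consequently the critical values of the Willmore energy are dense in $[20\pi,\infty)$, and there is no $\e$-regularity under area and mean curvature control alone.
\end{abstract}

\tableofcontents

\section{Introduction}
Consider an immersion $\Phi$ of a closed orientable surface $\Sigma$ into the round sphere $\s^3$. Write $H$ for the average of its principal curvatures and $\Ar$ for its tracefree second fundamental form. Its Willmore energy is
\begin{equation}\label{W}
W(\Phi)=\int_\Sigma(1+H^2)\dv=\frac12\int_\Sigma|\Ar|^2\dv+2\pi\chi(\Sigma).
\end{equation}
This energy is conformally invariant, and equals $\int H^2\dv$ after stereographic projection to $\R^3$. Its critical points, the Willmore immersions, solve $\Delta H+|\Ar|^2H=0$. By \eqref{W}, a bound on the total curvature amounts to a bound on both $W$ and the genus. We ask what remains of the compactness theory of Willmore immersions when only $W$ is bounded.

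With fixed topology, the energy is quantized in several senses. R.~Bryant \cite{Bry} proved that Willmore spheres have energy in $4\pi\mathbb N$. Using the $\e$-regularity of E.~Kuwert and R.~Sch\"atzle \cite{KS} and of T.~Rivi\`ere \cite{Riv}, Y.~Bernard and T.~Rivi\`ere \cite{BR} proved an energy identity for sequences with bounded energy and non-degenerating conformal class: energy concentrates at finitely many points, and bubbles account for all of it. For degenerating conformal classes, identities of this kind were obtained by P.~Laurain and T.~Rivi\`ere \cite{LR} under a condition on residues, and by D.~Martino \cite{Mart} under a bound on the index. Y.~Li, H.~Yin and J.~Zhou \cite{LYZ} expressed the possible loss in a collar in terms of its residue.

N.~Marque showed that the smallness assumption in the $\e$-regularity can be placed on the mean curvature only.

\begin{theo}[\cite{Marq}]\label{marque}
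Let $\Phi$ be a conformal Willmore immersion of the unit disk $\mathbb D$ into $\R^3$, whose Gauss map and conformal factor satisfy $\|\nabla\n\|_{L^2}+\|\nabla\lambda\|_{L^{2,\infty}}\le C_0$. If $\|H\nabla\Phi\|_{L^2}\le\e_0(C_0)$, then
$$\|H\nabla\Phi\|_{L^\infty(\mathbb D_{1/2})}\le C\|H\nabla\Phi\|_{L^2(\mathbb D)},$$
where $C$ depends on $C_0$ and on the smallest scale at which $\nabla\n$ concentrates.
\end{theo}

He also proved that this estimate remains uniform across a simple minimal bubble. The total curvature enters only through the constants, so one may hope to dispense with it and obtain a theory governed by $W$ alone. The known cases agree with this hope. Below $8\pi-\delta$ the genus is bounded, by E.~Kuwert, Y.~Li and R.~Sch\"atzle \cite{KLS}. At the level $8\pi$, L.~Heller and S.~Heller \cite[Theorem 2.9]{HH} proved that suitably centered minimizers of diverging genus subconverge to two great spheres with no loss of energy.

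Our main result shows that no such theory exists.

\begin{theo}\label{main}
Let $\s^1\subset\s^2\subset\s^3$ be a great circle and a great sphere, and let $\Lambda>20\pi$. There exist smooth Willmore immersions $\Phi_k:\Sigma_k\to\s^3$ of closed connected orientable surfaces such that
\begin{enumerate}
\item $W(\Phi_k)\to\Lambda$;
\item $\Phi_k$ converges as a varifold to $\s^2$ with multiplicity $5$, and away from $\s^1$ each of the five sheets converges smoothly;
\item in the sense of measures on $\s^3$,
$$(\Phi_k)_*\big(H_k^2\dv_k\big)\rightharpoonup\frac{\Lambda-20\pi}{2\pi}\,\mathcal H^1\llcorner\s^1.$$
\end{enumerate}
\end{theo}

The lost energy is thus an arbitrary positive number, and it lies on a curve. The limit measure has no atom, so $\int H_k^2$ tends to zero on every sequence of shrinking balls. All bubbles are therefore minimal, and in fact the necks of our surfaces are catenoids. We draw two consequences.

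\begin{cor}\label{dense}
The energies of closed connected orientable Willmore surfaces immersed in $\R^3$, or in $\s^3$, are dense in $[20\pi,\infty)$.
\end{cor}

\begin{cor}\label{noreg}
For every $\e_0>0$ there are closed Willmore immersions $\Phi_k$ into $\s^3$ with area at most $21\pi$ and $\int H_k^2\dv_k\le\e_0$, such that
$$\int_{\Phi_k^{-1}(B)}|H_k|^p\dv_k\to\infty$$
for every $p>2$ and every ball $B$ centered on $\s^1$.
\end{cor}

Our surfaces are only immersed, and we do not claim that $20\pi$ is optimal.

To prove theorem \ref{main} we join five spheres along the equator by four rows of small catenoids. A pattern with $q$ necks in each row is repeated $N$ times. To leading order, the energy of one pattern is the squared norm of the forces that would vanish on a minimal surface. We need a critical point of this squared norm at which the forces are not zero. The obstacle is that it is almost homogeneous in the neck size $e^{-L}$: the homogeneity is broken only through the logarithm $L$.

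We overcome this with a near resonance. The evenly spaced configuration is balanced, and its Hessian degenerates at an irrational frequency. At a rational frequency at distance about $q^{-2}$, the remaining eigenvalue cancels against a correction of order $1/L$ when $L$ is of order $q^2$. Near that value we find a non-degenerate critical point, whose energy $E_q$ is positive and exponentially small in $q$. It then suffices to take $N\simeq(\Lambda-20\pi)/E_q$. The number five enters through the inequality $0<\cos\frac{2\pi}5<\frac13$, which fixes the sign of a quartic coefficient.

Several ingredients come from earlier work. Balance equations for catenoidal necks are due to M.~Traizet \cite{Tra}; for singly periodic minimal surfaces see H.~Chen, P.~Connor and K.~Li \cite{CCL}. Solving modulo an approximate kernel is the usual scheme for gluing catenoids, surveyed by N.~Kapouleas in \cite{Kap}. The conformal model $\mathbb H^2\times\s^1$ is the one used for Willmore surfaces of revolution in \cite{LS}. Apart from standard elliptic theory, the proof is self-contained.

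Section \ref{secred} introduces the reduced energy and finds its critical point. Section \ref{seclin} constructs approximate solutions and proves the linear estimates. In section \ref{secper} they are corrected into periodic Willmore immersions, which are closed up in section \ref{secclosed}. The lattice computations are in the appendix.

\section{The reduced energy of a configuration of necks}\label{secred}
Throughout, $q$ is a large integer and $\e>0$ satisfies $\log\frac1\e\asymp q^2$. The symbols $C$, $O(\cdot)$ and $\asymp$ are uniform in $q$, while $O^*(\cdot)$ allows a fixed power of $\log q$. We write $A\lesssim B$ or $A=O_q(B)$ when $|A|\le q^CB$. Any positive power of $\e$ absorbs such a loss.

\subsection{Definition of the reduced energy}
Let $\mathcal C_1,\dots,\mathcal C_5$ be copies of the cylinder $\C/q\Z$, with coordinate $w=x+iy$. We call them sheets. Set
\begin{equation}\label{G}
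G(w)=\log\Big|2\sin\frac{\pi w}q\Big|=\frac{\pi|y|}q-\sum_{k\ge1}\frac1k\,e^{-2\pi k|y|/q}\cos\frac{2\pi kx}q,
\end{equation}
so that $\Delta G=2\pi\delta_0$.

The necks are indexed by pairs $\nu=(i,x^0_\nu)$, with $i\in\{1,2,3,4\}$ and $x_\nu^0\in(\Z+\frac i2)/q\Z$. We call $i$ the row of $\nu$; this neck will join $\mathcal C_i$ to $\mathcal C_{i+1}$. Put $\alpha_\nu=\mathbf e_i-\mathbf e_{i+1}\in\R^5$, and let $\one$ denote a vector all of whose entries are $1$. A family indexed by the necks is called even or odd according to its behavior under $(i,x^0)\mapsto(i,-x^0)$.

A \emph{configuration} $p=(c,x,z)$ consists of even sizes $c_\nu$ with $|c_\nu|\asymp\e$, even heights $z_\nu\lesssim\e$, and real positions $x_\nu$ such that $x_\nu-x_\nu^0$ is odd and less than $\frac1{10}$ in absolute value. \emph{Distances and derivatives in $p$ always refer to the variables $(c/\e,x,z/\e)$.} With $\bar z$ the mean of the $z_\nu$, define the $\R^5$-valued functions
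$$V=\bar z\one+\sum_\nu c_\nu\alpha_\nu G(w-x_\nu),\qquad D_\nu=z_\nu\one+c_\nu\alpha_\nu\log\frac{2|w-x_\nu|}{|c_\nu|}-V.$$
The components $i$ and $i+1$ of $D_\nu$ are harmonic for $|w-x_\nu|<\frac14$. They measure the mismatch between a catenoid and the graphs of $V_i$ and $V_{i+1}$.

Let $\mathcal J$ be the space of functions
$$J=\sum_\nu f_\nu G(w-x_\nu)-d_\nu\alpha_\nu\,\partial_xG(w-x_\nu),$$
where $f_\nu\in\mathrm{span}(\mathbf e_i,\mathbf e_{i+1})$ is even, $d_\nu\in\R$ is odd, and $\sum f_\nu=0$. They decay exponentially in $|y|$. Define
\begin{align*}
\ell(J)&=-\sum_\nu\big(f_\nu\cdot D_\nu(x_\nu)+d_\nu\,\alpha_\nu\cdot\partial_xD_\nu(x_\nu)\big),\\
\|J\|_*^2&=\lim_{\delta\to0}\Big(\int_{\{|w-x_\nu|>\delta\ \forall\nu\}}|J|^2+2\pi\sum_\nu d_\nu^2\log\frac{2\delta}{|c_\nu|}\Big).
\end{align*}
Up to $O_q(\e)|(f,d)|^2$, the quantity $\|J\|_*^2$ is the sum over $j$ of the integrals of $J_j^2$ outside the disks of radius $|c_\nu|/2$ around its poles. Expanding $J_j$ on a fixed annulus around each pole therefore gives $|(f,d)|^2\le C\|J\|^2_*$.

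Let $\Gamma(x)=\frac{q^2}{4\pi}\sum_{k\ge1}k^{-3}\cos\frac{2\pi kx}q$. Then $\Gamma=O(q^2)$, $\Gamma'=O(q)$ and $\Gamma''=\pi G$. From \eqref{G} and Parseval's formula,
\begin{equation}\label{norm}
\begin{aligned}
\|J\|_*^2={}&\sum_{\mu,\nu}f_\mu\cdot f_\nu\,\Gamma(x_\mu-x_\nu)+2\pi\sum_\nu d_\nu^2\Big(\log\frac q{|c_\nu|}+C_*\Big)\\
&+\sum_{\mu\ne\nu}\big(2d_\mu\,\alpha_\mu\cdot f_\nu\,\Gamma'-d_\mu d_\nu\,\alpha_\mu\cdot\alpha_\nu\,\Gamma''\big)(x_\mu-x_\nu),
\end{aligned}
\end{equation}
where $C_*$ is an absolute constant by scaling. Here and below, pairs of necks with no common sheet contribute nothing.

\begin{de}
The reduced energy is $E(p)=\pi^2\max_{J\in\mathcal J}\big(2\ell(J)-\|J\|_*^2\big)$, that is, $\pi^2$ times the squared dual norm of $\ell$.
\end{de}

By \eqref{norm}, $E$ and its derivatives of any fixed order are $\lesssim\e^2$. Adding a constant to $z$ does not change $E$. We now fix
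$$\varphi=\frac{1+\sqrt5}2,\qquad\gamma=\cos\frac{2\pi}5=\frac1{2\varphi},\qquad\beta_0=1-\gamma,\qquad a^*=(\varphi,1,-1,-\varphi).$$
With the convention $a_0=a_5=0$ for vectors of $\R^4$, we have
\begin{equation}\label{eigen}
a^*_{i-1}+a^*_{i+1}=2\gamma a_i^*.
\end{equation}
The goal of this section is the following result.

\begin{theo}\label{crit}
For infinitely many $q$ there exist $\e$ with $\log\frac1\e\asymp q^2$ and a critical point $p^0$ of $E$ with
$$c_\nu=\e(a_i^*+o(1)),\qquad x_\nu=x_\nu^0+o(1),\qquad\bar z=0,\qquad\e^2\lesssim E(p^0)\lesssim\e^2.$$
Moreover the Hessian of $\e^{-2}E$ at $p^0$, restricted to $\{\bar z=0\}$, has an inverse of norm $\lesssim1$.
\end{theo}

\subsection{Choice of the period}
For $a\in\R^4$, $k\in[0,1]$ and $\sigma=1-2k$, define a symmetric $4\times4$ matrix $M_k(a)$ by
\begin{equation}\label{M}
(M_k(a)v)_i=(1-\sigma^2)a_i^2v_i-\sum_{j=i\pm1}a_ia_j(v_i-\sigma v_j).
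\end{equation}
By lemma \ref{det}, the zeros of $k\mapsto\det M_k(a^*)$ in $[0,1]$ are simple. They are $0$, $1$, $\beta_0$, $1-\beta_0$, $k_1$ and $1-k_1$, where $k_1\notin\mathbb Q(\sqrt5)$. Further, $\ker M_{\beta_0}(a^*)=\R\one$.

\begin{lem}\label{period}
For infinitely many $q$ we have $\mathrm{dist}(qk_1,\Z)\ge\frac15$, and there exists $\beta\in\frac1q\Z$ with $0<\beta_0-\beta\asymp q^{-2}$.
\end{lem}
\begin{proof}
Let $\mathsf f_n$ be the Fibonacci numbers. For $q_n=2\mathsf f_{2n}$ and $\beta=1-\mathsf f_{2n-1}/q_n$ we have $\beta_0-\beta=\varphi^{-2n}/q_n\asymp q_n^{-2}$.

For the other condition we use a classical argument of Pisot. Suppose $|q_nk_1-j_n|<\frac15$ with $j_n\in\Z$ for all large $n$. Since $q_{n+1}=3q_n-q_{n-1}$, the integer $j_{n+1}-3j_n+j_{n-1}$ has absolute value less than $1$, so it vanishes. Then $k_1=\lim j_n/q_n\in\mathbb Q(\sqrt5)$, a contradiction.
\end{proof}

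From now on $q$ and $\beta$ are those of lemma \ref{period}.

\subsection{An unbalanced critical point: proof of theorem \ref{crit}}
We eliminate variables in stages, using the following property of Schur complements. Suppose a matrix is $\lesssim1$ and one of its diagonal blocks has inverse $\lesssim1$. Then the matrix has inverse $\lesssim1$ if and only if the Schur complement of that block does.

\step{1}{Elimination of the heights}
The heights contribute $-\sum z_\nu f_\nu\cdot\one$ to $\ell(J)$. These linear forms make up the annihilator of
$$\mathcal J_0=\{J\in\mathcal J:\ f_\nu\in\R\alpha_\nu\text{ for all }\nu\}.$$
If $\bar z=0$, the dual norm of this form is $\gtrsim|z|$. Indeed one can test it with $d=0$ and $f_\nu=z_\nu(\mathbf e_i+\mathbf e_{i+1})+t_i\alpha_\nu$, choosing the four constants $t_i$ so that $\sum f_\nu=0$. Hence $E$ is quadratic in $z$, with Hessian $\gtrsim\e^2$ on $\{\bar z=0\}$. Its minimum is attained at some $z\lesssim\e$, and is computed by replacing $\mathcal J$ with $\mathcal J_0$.

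The elements of $\mathcal J_0$ are the variations of $V$ under variations $(\delta c,\delta x)$ for which $\delta c$ has zero sum on each row. For these, $f_\nu=\delta c_\nu\alpha_\nu$ and $d_\nu=c_\nu\delta x_\nu$. Since $G(w)=\log(2\pi|w|/q)+O(|w|^2)$, we get $\ell(J)=d\mathcal A(\delta c,\delta x)$, where
$$\mathcal A=\frac12\sum_{\mu\ne\nu}\alpha_\mu\cdot\alpha_\nu\,c_\mu c_\nu\,G(x_\mu-x_\nu)+\sum_\nu c_\nu^2\Big(\log\frac{\pi|c_\nu|}q-\frac12\Big).$$
Introduce coordinates
$$c_\nu=e^{-L}a_i(1+\eta_\nu),\qquad x_\nu=x_\nu^0+u_\nu,\qquad a\in a^*+(a^*)^\perp.$$
Here $X=(\eta,u)$ ranges over the space $\mathcal X$ where $u$ is odd and $\eta$ is even with zero sum on each row. We give $\mathcal X$ the sup norm, and take gradients for the product $\langle X,\tilde X\rangle=\frac1q\sum_\nu X_\nu\cdot\tilde X_\nu$. Set
$$U(X)=-\frac{e^{2L}}q\big(\mathcal A(X)-\mathcal A(0)\big),\qquad\g(\xi,\xi)=\frac{e^{2L}}q\|J_\xi\|_*^2,$$
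where $J_\xi$ is the variation of $V$ in the direction $\xi\in\mathcal X$. Then
\begin{equation}\label{lagr}
\min_zE=\pi^2q\max_{\xi\in\mathcal X}\mathcal M,\qquad\mathcal M(X,a,L,\xi)=e^{-2L}\big(2\langle\nabla U,\xi\rangle-\g(\xi,\xi)\big).
\end{equation}

Put $L_1=\beta_0/(2(\beta_0-\beta))\asymp q^2$. Both $U$ and $\g$ extend holomorphically to $\|X\|<\frac1{20}$, $|a-a^*|<\frac1{20}$ and $|L-L_1|<L_1/2$. Along a row, the sums of $|G|$ and of $|G'|$ are $O(q)$ and $O(\log q)$. On this domain we therefore have
\begin{equation}\label{boundU}
\nabla U=(\mathsf A\eta,0)+O^*(1),\qquad\mathsf A=2L\,\mathrm{diag}(a_i^2)+O(q),
\end{equation}
with $\mathsf A$ a linear operator independent of $X$. By Cauchy's inequalities, the derivatives of the $O^*(1)$ term are $O^*(1)$ on a smaller ball. Also $\nabla U(0)=0$, by the symmetries of the lattice.

By \eqref{norm}, $q\g$ is a sum over pairs of necks. Each term has coefficients $O(q^2)$ and depends on $X$ only through those two necks. Viewing $\g$ as an operator, we get
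\begin{equation}\label{boundg}
\|\g\xi\|\le Cq^3\|\xi\|,\qquad\|(\nabla_X\g)(\xi,\xi)\|\le Cq^3\|\xi\|^2.
\end{equation}

\step{2}{The Hessian of $U$ at the lattice}
The Taylor coefficients of $U$ at $0$ are invariant under the translation $x^0\mapsto x^0+1$. They thus respect the decomposition into frequencies $k\in\frac1q\Z/\Z$. The frequency $0$ does not occur in $\mathcal X$. By lemma \ref{quad}, the $uu$ block of $\nabla^2U(0)$ acts at frequency $k$ by $\pi^2M_k(a)$.

Let $X_\beta=(0,\sin2\pi\beta x_\nu^0)$, let $\Pi$ be the orthogonal projection onto $\mathcal Z=X_\beta^\perp$, and let $\mathcal N=\Pi\nabla^2U(0)|_{\mathcal Z}$. We claim that
\begin{equation}\label{Ninv}
\|\mathcal N^{-1}\|=O^*(q)\qquad\text{for }|a-a^*|\le q^{-3/2}.
\end{equation}
Take first $a=a^*$. By lemma \ref{period}, every frequency other than $0$ and $\pm\beta$ is at distance at least $1/(5q)$ from the zeros of $\det M_k(a^*)$. The sum of $\|M_k(a^*)^{-1}\|$ over these frequencies is then $O(q\log q)$. At $\pm\beta$ we invert only on $\one^\perp$, where the inverse is bounded. So the $uu$ block of $\mathcal N$ has inverse $O^*(q)$ in the sup norm.

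Changing $a$ perturbs this block by $O^*(q^{-3/2})$. By \eqref{boundU}, the $\eta\eta$ block has inverse $O(q^{-2})$ and the mixed blocks are $O^*(1)$. This proves \eqref{Ninv}.

\step{3}{A normal form for $U$}
For $|B|\le\rho:=q^{-1}(\log q)^{-C}$, the contraction principle gives a holomorphic solution
$$X_*(B)=B(X_\beta+Z_1)+Z_2(B),\qquad Z_1,\,Z_2(B)\in\mathcal Z,$$
of $\Pi\nabla U(X_*)=0$. Here $Z_1=-\mathcal N^{-1}\Pi\nabla^2U(0)X_\beta$ has frequency $\beta$ and is $O^*(q^{-3/2})$, while $\mathcal NZ_2=O^*(|B|^2)$.

Let $F(B)=U(X_*(B))$. Then $F=F_2B^2+O^*(|B|^3)$ for $|B|\le\rho$. The coefficients of $B^3$ and $B^5$ are averages of terms with frequencies $\pm\beta,\pm3\beta,\pm5\beta$, so they vanish. Cauchy's inequalities yield
\begin{equation}\label{F}
F(B)=F_2B^2+F_4B^4+O^*(q^3|B|^6)\qquad\text{for }|B|\le\rho/2.
\end{equation}
By lemma \ref{quartic}, $F_4\to-\lambda$ for a constant $\lambda>0$.

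The coefficient $F_2(a,L)$ is the critical value of the quadratic part of $U$ over
$$u_\nu=v_i\sin2\pi\beta x_\nu^0,\qquad\eta_\nu=\theta_i\cos2\pi\beta x^0_\nu,\qquad v\in\one+\one^\perp.$$
This description makes sense for $a$ in a fixed neighborhood of $a^*$. By lemma \ref{quad} the quadratic part equals
$$\frac{\pi^2}4\,v\cdot M_\beta(a)v+\sum_ir_i\theta_i+\frac L2\sum_ia_i^2\theta_i^2+O(q)|\theta|^2,$$
where $r_i$ is a polynomial in $(a,v,\beta)$ with value $\pi\beta_0(a_i^*)^2$ at $(a^*,\one,\beta_0)$. Eliminating $\theta$ replaces the last three terms by $-\sum r_i^2/(2La_i^2)+O(q^{-3})$.

By lemma \ref{det}, when $\beta=\beta_0$ the first term has a non-degenerate critical point in $(a,v)$ at $(a^*,\one)$. For general $\beta$, its value at that point is $\pi^2|a^*|^2\beta(\beta_0-\beta)$. Hence $F_2(\cdot,L)$ has a non-degenerate critical point $a(L)=a^*+O(q^{-2})$, and
$$F_2(a(L),L)=\kappa\Big(\frac1{L_1}-\frac1L\Big)+O(q^{-3}),\qquad\kappa=\frac{\pi^2}2\beta_0^2|a^*|^2.$$
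This function has a real zero $L_0=L_1(1+o(1))$. By Cauchy's inequalities, its derivative there is $\kappa L_0^{-2}(1+o(1))$.

We now rescale:
$$B=\frac{\hat B}{L_0},\qquad a=a(L_0)+\frac{\hat a}{L_0},\qquad L=L_0+s.$$
Since $L_0\asymp q^2$, \eqref{F} gives, uniformly on bounded complex sets,
\begin{equation}\label{Fhat}
L_0^4F\longrightarrow\hat F=(\kappa s+R(\hat a))\hat B^2-\lambda\hat B^4,
\end{equation}
where $R$ is a non-degenerate quadratic form. On such sets,
$$X_*=O(q^{-2}),\qquad X':=\partial_BX_*=X_\beta+O^*(q^{-1}),\qquad\Pi\nabla^2U(X_*)X'=0.$$
Also, \eqref{Ninv} remains true for $\mathcal N_*=\Pi\nabla^2U(X_*)|_{\mathcal Z}$.

\step{4}{Reduction of $\mathcal M$ to six variables}
Write $X=X_*+Z$ and $\xi=bX'+\zeta$, with $Z,\zeta\in\mathcal Z$ and $b=\hat b/L_0^4=O(q^{-8})$. The equations $\partial_\zeta\mathcal M=0$ and $\partial_Z\mathcal M=0$ are $\Pi\nabla U=\Pi\g\xi$ and $2\Pi\nabla^2U\,\xi=\Pi(\nabla_X\g)(\xi,\xi)$. By \eqref{boundU} and \eqref{boundg}, they take the form
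\begin{align*}
\mathcal N_*Z&=O^*\big(\|Z\|^2+q^3\|\xi\|\big),\\
\mathcal N_*\zeta&=O^*\big(\|Z\|\,\|\xi\|+q^3\|\xi\|^2\big).
\end{align*}
Apply $\mathcal N_*^{-1}$. The resulting holomorphic map sends the set $\{\|Z\|\le q^{-7/2},\ \|\zeta\|\le q^{-10}\}$ into its dilate by a factor $O^*(q^{-1/2})$. It is therefore a contraction on the set of half that size. Its fixed point depends holomorphically on $(\hat B,\hat a,s,\hat b)$ and is real for real data. At this point the $(Z,\zeta)$ block of the Hessian of $e^{2L_0}\mathcal M$ has inverse $\lesssim1$.

At the fixed point,
$$\langle\nabla U,X'\rangle=\partial_BF+O^*(q^{-7}),\qquad\langle\nabla U,\zeta\rangle=\g(\xi,\zeta)=O(q^{-15}),$$
and $\g(\xi,\xi)=b^2\g(X',X')+O(q^{-15})$.

Let $\g^0$ be the positive definite form $\g$ at $(X,a,L)=(0,a(L_0),L_0)$. The first equation above gives $Z=O^*(q^{-4})$, so $X=O(q^{-2})$ and $\g-\g^0=O(q)$. By \eqref{norm} and \eqref{boundg},
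$$\g^0(X_\beta,X_\beta)=\pi|a^*|^2L_0+O(q),\qquad\g^0(X'-X_\beta,X'-X_\beta)=O^*(q).$$
The Cauchy--Schwarz inequality then gives $\g(X',X')=\pi|a^*|^2L_0(1+o(1))$. As $L_0^{-7}\asymp q^{-14}$, we conclude from \eqref{Fhat} that
\begin{equation}\label{limit}
L_0^7e^{2L_0}\mathcal M\longrightarrow e^{-2s}\big(2\hat b\,\partial_{\hat B}\hat F-\pi|a^*|^2\hat b^2\big).
\end{equation}
The convergence is uniform on bounded complex sets, so it holds with all derivatives.

\step{5}{Conclusion}
Maximizing the limit in $\hat b$ leaves a positive multiple of the square of
$$e^{-s}\partial_{\hat B}\hat F=e^{-s}\big(2(\kappa s+R(\hat a))\hat B-4\lambda\hat B^3\big).$$
Because $\kappa$ and $\lambda$ are both positive, this function has the real critical point
$$\hat a=0,\qquad s=\frac32,\qquad\hat B=\sqrt{\frac\kappa{4\lambda}},$$
with value $2\kappa\hat Be^{-s}\ne0$. Its Hessian there is block diagonal. The $\hat a$ block is a non-zero multiple of $R$. The $(\hat B,s)$ block is
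$$e^{-s}\begin{pmatrix}-24\lambda\hat B&2\kappa\\2\kappa&-2\kappa\hat B\end{pmatrix},$$
whose determinant is $8\kappa^2e^{-2s}$.

So the limit in \eqref{limit} has a non-degenerate real critical point with positive value, and this point persists for large $q$. Let $\e=e^{-L}$ there. By \eqref{lagr} we obtain a critical point $p^0$ of $E$ with $E(p^0)\asymp qL_0^{-7}\e^2$. All the changes of variables above, and their inverses, have derivatives $\lesssim1$. All the eliminated blocks have inverses $\lesssim1$. The bound on the inverse Hessian follows.\qed

\section{Approximate Willmore immersions and linear estimates}\label{seclin}
\subsection{The approximate immersions}
For $0<\tau\le\e$, consider $(\R/q\Z)\times\R^2$ with the metric
\begin{equation}\label{ambient}
dx^2+dy^2+\cosh^2(\tau y)\,dz^2.
\end{equation}
This is the product of a circle and a hyperbolic plane of curvature $-\tau^2$. \emph{All estimates below are uniform in $\tau$.} In the hyperboloid model one checks that the curves
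$$z=z_0+\Upsilon_m(y),\qquad\Upsilon_m(y)=\tau^{-1}\arsinh(m\tanh\tau y),$$
are geodesics. Their products with the circle are totally geodesic cylinders. We use the functional
\begin{equation}\label{calW}
\mathcal W=\int\big(H^2-\tau^2\langle\n,\partial_x\rangle^2\big)\dv=\int\Big(\frac12|\Ar|^2+K\Big)\dv,
\end{equation}
where $K$ is the Gauss curvature and the equality is the Gauss equation. Its Euler--Lagrange equation is conformally invariant, and we call its solutions Willmore.

Let $p$ be within distance $1/q$ of $p^0$. Near a neck $\nu$ of row $i$, write $r=|w-x_\nu|$. Remove the disk $\{r<|c_\nu|/2\}$ from $\mathcal C_i$ and $\mathcal C_{i+1}$, and identify the two boundary circles pointwise. Doing so for every $\nu$ produces a connected orientable surface $P$ with ten ends. On the two sheets near $\nu$ we use coordinates $(t,\theta)$ defined by
$$w-x_\nu=\tfrac12|c_\nu|e^{|t|+i\theta},\qquad t>0\text{ on }\mathcal C_i.$$
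The \emph{neck} is the region $\{r\le\frac1{16}\}$ of these two sheets. Its length in $t$ is $O(q^2)$.

Let $\chi(r)$ be a cutoff equal to $1$ for $r\le\frac1{16}$ and to $0$ for $r\ge\frac18$. Let $\varrho=|c_\nu|\cosh t=r+c_\nu^2/4r$ on the necks. Extend it smoothly so that $\varrho\asymp1$ elsewhere and $\varrho=1$ for $r\ge\frac18$. In the following formulas on $\mathcal C_j$, sums run over the necks attached to $\mathcal C_j$. Define
$$g_0=\Big(1+\sum\frac{\chi c_\nu^2}{4r^2}\Big)^2|dw|^2,\qquad\Lc=\Delta_{g_0}+\sum\frac{2\chi c_\nu^2}{\varrho^4},\qquad h=(-1)^j\sum\Delta(\chi D_{\nu,j}).$$
The function $h$ is $O_q(\e)$ and is supported in the annuli $\frac1{16}\le r\le\frac18$. Integrals and $L^2$ norms on $P$ refer to $g_0$ unless otherwise stated. All functions on $P$ are assumed invariant under $x\mapsto-x$ and $y\mapsto-y$.

Consider the map given on $\mathcal C_j$ by
\begin{equation}\label{ansatz}
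w\longmapsto\Big(w+\sum\frac{\chi c_\nu^2}{4(\bar w-x_\nu)},\ V_j+\sum\chi D_{\nu,j}\Big).
\end{equation}
On a neck this is exactly the catenoid $(x_\nu+|c_\nu|\cosh t\,e^{i\theta},\,z_\nu+c_\nu t)$, and
$$\Lc=\varrho^{-2}(\partial_t^2+\partial_\theta^2+2\sech^2t)$$
is its Euclidean Jacobi operator. On the ends, $V_j=\bar z+m_j|y|+O_q(\e e^{-2\pi|y|/q})$ with $m_j=O(\e)$.

Let $\tilde\chi(y)$ be an even cutoff, equal to $0$ for $|y|\le1$ and to $1$ for $|y|\ge2$. Let $\vec N$ equal $(-1)^j\sech(\tau y)\partial_z$ outside the necks, and the corresponding Euclidean unit normal of the catenoid for $r\le\frac1{32}$. In between we interpolate with a cutoff.

Given $\omega=(v,l,l')$, with $v$ a function on $P$ and $l,l'\in\R^5$, define $\Phi_{p,\omega}$ by adding to \eqref{ansatz} the vector
$$\tilde\chi\,\big(l_j+\Upsilon_{m_j+l'_j}(|y|)-m_j|y|\big)\,\partial_z+v\vec N.$$
The corresponding normal displacement is approximately
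$$\hat\omega=v+(-1)^j\tilde\chi\,(l_j+l_j'|y|).$$
We measure H\"older norms in the metric $\varrho^{-2}g_0$, which has uniformly bounded geometry, and set
$$\|\omega\|=\|\cosh(y/q)\varrho^{-1}v\|_{C^{4,1/2}}+|l|+|l'|,\qquad\|Y\|_{\mathbf Y}=\|\cosh(y/q)\varrho^3Y\|_{C^{0,1/2}}.$$
To differentiate in $p$, we regard $v/\varrho$ as the unknown and identify the surfaces $P$ with one another. The identification preserves $(t,\theta)$ for $r\le\frac1{32}$, preserves $w$ outside the necks, and is interpolated in between.

Let $\mathcal E(p,\omega)$ be the Euler--Lagrange operator of $\mathcal W$ at $\Phi_{p,\omega}$, normalized by $\delta\mathcal W=\int\mathcal E\,\langle\delta\Phi,\n\rangle\dv_{g_0}$.

\begin{lem}\label{expansion}
Measure $\mathcal E$ in $\mathbf Y$, and $H$ by $\|\cosh(y/q)\varrho H\|_{C^{2,1/2}}$. For $\|\omega\|\le\sqrt\e$, both are smooth functions of $(p,\omega)$, whose derivatives of any fixed order are $\lesssim1$. At $\omega=0$, they and their $p$-derivatives are $\lesssim\e$. Moreover
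\begin{gather*}
H=\tfrac12(h+\Lc\hat\omega)+O_q(\e^2+\|\omega\|^2),\qquad\mathcal E=\tfrac12\Lc(h+\Lc\hat\omega)+O_q(\e^2+\|\omega\|^2),\\
\partial_\omega\mathcal E(p,0)\,\omega=\tfrac12\Lc^2\hat\omega+O_q(\e\|\omega\|).
\end{gather*}
\end{lem}
\begin{proof}
Work on a unit ball of $\varrho^{-2}g_0$ and rescale by $\varrho$. Then $H$ and $\mathcal E$ are fixed smooth functions of the jets of the immersion and of the metrics. At a Euclidean minimal surface with Jacobi operator $\Lc$, both vanish, and their linearizations are $\frac12\Lc$ and $\frac12\Lc^2$. We apply Taylor's formula in three regions.

On a neck, $\Phi_{p,0}$ is a catenoid, with uniformly bounded rescaled geometry. The ambient metric is Euclidean up to $O(\tau^2)$, and $\vec N$ is the normal up to $O(\e)$.

On the rest of $\{|y|\le3\}$, $\Phi_{p,0}$ is a horizontal plane displaced vertically by $O_q(\e)$ and horizontally by $O(\e^2)$. Since $V_j$ is harmonic, the Laplacian of the height is $(-1)^jh+O(\e\tau^2)$.

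For $|y|\ge2$, the surface is a graph $z=\mathrm{const}+\Upsilon_m(|y|)+\sech(\tau y)\,\tilde v$, where
$$m=m_j+l_j',\qquad\tilde v=(-1)^jv+\cosh(\tau y)\,(V_j-\bar z-m_j|y|).$$
For $y>0$ its slopes in an orthonormal frame are $\tilde v_x$ and $\cosh(\tau y)\Upsilon_m'+\tilde v_y-\tau\tanh(\tau y)\tilde v$. The function $\cosh(\tau y)\Upsilon'_m$ is smooth in $m$ uniformly in $(y,\tau)$, and it is $O(m)$ together with its $y$-derivatives. Thus $H$ and $\mathcal E$ are uniformly smooth functions of $m$ and of the jet of $\tilde v$.

They vanish when $\tilde v=0$, because the surface is then totally geodesic. Their linear parts are the flat ones, up to coefficients $O(|m|+\tau)$. Finally, the second term of $\tilde v$ is $O_q(\e e^{-|y|/q})$, and its Laplacian is $O_q(\e\tau e^{-|y|/q})$. Since $\tau\le\e$, all the assertions follow.
\end{proof}

\subsection{Control of the linearized operator}
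The functions
$$\phi_1=\tanh t,\qquad\phi_2=1-t\tanh t,\qquad\phi_3=\sech t\cos\theta$$
are the Jacobi fields of a catenoid induced by changing $z_\nu$, $c_\nu$ and $x_\nu$. Fix an even cutoff $\psi(t)\ge0$, not identically zero and supported in $|t|<1$. Let $\mathbf K$ be the space of invariant linear combinations of the functions $\psi\varrho^{-3}\phi_k$ on all the necks. On each neck, the matrix $\int\psi\varrho^{-3}\phi_k\phi_{k'}$ is diagonal, with entries $\asymp\e^{-1}$.

Let $\mathbf H$ be the space of $v\in W^{2,2}_{\rm loc}(P)$ that have polynomial growth, are orthogonal to $\mathbf K$, and satisfy $\Lc v\in L^2$.

\begin{lem}\label{coercive}
Every $v\in\mathbf H$ satisfies
$$\int_P(1+|y|)^{-6}\varrho^{-4}v^2\lesssim\|\Lc v\|_{L^2}^2.$$
The space $\Lc\mathbf H$ is closed in $L^2$, of codimension $\dim\mathbf K-5=\dim\mathcal J$.
\end{lem}
\begin{proof}
Put $\delta=\|\Lc v\|_{L^2}$. Let $\Theta$ be the $W^{2,2}$ norm of $v$ on $\{|y|\le3\}$ minus the regions $\{r<\frac1{32}\}$. In this proof, $H^1$ norms on a neck are taken for $dt^2+d\theta^2$. Note that $\|\varrho\Lc v\|_{L^2(dtd\theta)}\le\delta$.

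\step{1}{Estimates on a neck}
Expand $v$ in the modes $\cos k\theta$. For $k=0$, the homogeneous solutions are $\phi_1$ and $\phi_2$. For $k=1$, they are $\phi_3$ and
$$\phi_4=(\sinh t+t\sech t)\cos\theta.$$
In both cases, solve the equation by variation of constants from $t=0$. The kernel is $\lesssim\cosh t/\cosh t'$, so the particular solution and its derivative are $\lesssim\varrho\delta$. Orthogonality to $\mathbf K$ then bounds the coefficients of $\phi_1,\phi_2,\phi_3$ by $O_q(\e\delta)$. The modes $k\le1$ of $v$ therefore sum to
$$k_\nu|c_\nu|\phi_4+O_q(\varrho\delta),\qquad k_\nu\lesssim\delta+\Theta.$$

Now let $f$ contain only modes $k\ge2$ and vanish on the boundary of the neck. For $1\le\varsigma\le\frac32$,
\begin{align*}
-\int\varrho^{2-\varsigma}f\,\Lc(\varrho^\varsigma f)\,dtd\theta&=\int\big(f_t^2+f_\theta^2-(\varsigma^2\tanh^2t+2\sech^2t)f^2\big)\,dtd\theta\\
&\ge\int\Big(f_t^2+\frac7{16}f_\theta^2\Big)\,dtd\theta.
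\end{align*}
Write the modes $k\ge2$ of $v$ as $v'+v''$, where $v'$ has zero boundary values and $\Lc v''=0$. Taking $\varsigma=1$ gives $\|v'/\varrho\|_{H^1}\le C\delta$. Taking $\varsigma=\frac32$, after subtracting an extension of the boundary values, gives $\|v''/\varrho^{3/2}\|_{H^1}\le C\Theta$.

Altogether, the $H^1$ norm of $(v-k_\nu|c_\nu|\phi_4)/\varrho$ is $\lesssim\delta+\Theta$ on the neck. On the annuli $\sqrt\e\le r\le2\sqrt\e$, it is $\lesssim\delta+\e^{1/4}\Theta$.

\step{2}{Estimates on a sheet}
On these annuli, $|c_\nu|\phi_4=\pm(x-x_\nu)+O_q(\e r)$, with the corresponding bounds on derivatives. Interpolate across them between $v$ and $\pm k_\nu(x-x_\nu)$. This gives a function $\tilde v$ on the whole cylinder $\mathcal C_j$. It is even in $y$ and vanishes at the $x_\nu$ attached to $\mathcal C_j$.

For $r\ge\sqrt\e$, the potential of $\Lc$ is at most $C\e\varrho^{-2}$. Step 1 therefore gives
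$$\|\Delta\tilde v\|_{L^2(\mathcal C_j)}\lesssim\delta+\e^{1/4}\Theta.$$
The non-zero Fourier modes of $\tilde v$ in $x$ are $\lesssim\|\Delta\tilde v\|_{L^2}$ in $W^{2,2}(\mathcal C_j)$. The zero mode has zero derivative at $y=0$, and its value there is controlled by $\tilde v(x_\nu)=0$. It is thus $\lesssim(1+|y|)^{3/2}\|\Delta\tilde v\|_{L^2}$.

In particular $\Theta\lesssim\delta+\e^{1/4}\Theta$, whence $\Theta\lesssim\delta$. This proves the inequality, and the closedness of $\Lc\mathbf H$.

\step{3}{The codimension}
Drop the orthogonality conditions for a moment. Then $\Delta_{g_0}$ is onto $L^2$. Indeed, solving on the ends by Fourier series reduces the problem to compactly supported data, for which there is a solution of linear growth. The kernel of $\Delta_{g_0}$ has dimension $5$, since an element is determined up to a constant by five slopes with zero sum.

The operator $\Lc$ is a compact perturbation of $\Delta_{g_0}$. Hence its index on $\mathbf H$ is $5-\dim\mathbf K$, and it is injective there. Finally, the symmetric families $(f,d)$ form a space of dimension $\dim\mathbf K$, on which $\sum f_\nu=0$ imposes five independent conditions.
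\end{proof}

\begin{lem}\label{inverse}
For each $Y\in\mathbf Y$ there is a unique $\omega$ of finite norm with $v\perp\mathbf K$ and $\Lc^2\hat\omega-Y\in\mathbf K$. It satisfies $\|\omega\|\lesssim\|Y\|_{\mathbf Y}$.
\end{lem}
\begin{proof}
Assume $\|Y\|_{\mathbf Y}=1$. By lemma \ref{coercive}, $\mathbf H$ is a Hilbert space for $\|\Lc\cdot\|_{L^2}$, on which $f\mapsto\int Yf$ has norm $\lesssim1$. Its Riesz representative $f_0$ satisfies $\Lc^2f_0-Y\in\mathbf K$. Testing against the functions $\psi\varrho\phi_k$ shows that this element of $\mathbf K$ is $\lesssim1$ in $\mathbf Y$. Lemma \ref{coercive} and the interior Schauder estimates then bound $f_0/\varrho$ in $C^{4,1/2}$ on $\{|y|\le3\}$.

On an end, $\Delta f_0\in L^2$ and $\Delta^2f_0=Y$. The non-constant harmonic modes have rates at least $2\pi/q$, which exceeds $1/q$. Separating variables gives first $\Delta f_0=O_q(e^{-|y|/q})$. It then shows that $f_0$ is an affine function of $|y|$, with coefficients $\lesssim1$, plus $O_q(e^{-|y|/q})$. So $f_0=\hat\omega$ with $\|\omega\|\lesssim1$.

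If $Y=0$, integration by parts gives $\Lc\hat\omega=0$, and so $\omega=0$ by lemma \ref{coercive}.
\end{proof}

\subsection{Computation of the linearized energy}
\begin{lem}\label{energy}
We have $\ \frac14\min_{v\in\mathbf H}\|h+\Lc v\|^2_{L^2}=E(p)+O_q(\e^{5/2})$.
\end{lem}
\begin{proof}
The minimum is the squared norm of the projection of $h$ onto $(\Lc\mathbf H)^\perp$. We show that this space is close to a copy of $\mathcal J$.

Let $J\in\mathcal J$ with $\|J\|_*=1$. Near $x_\nu$, for $j=i,i+1$,
$$J_j=f_{\nu,j}\log r+k_{\nu,j}-d_\nu\alpha_{\nu,j}\frac{\cos\theta}r+O_q(r),\qquad k_{\nu,j}\lesssim1.$$
On the catenoid there is a unique function $J^0(t)$ with the following two properties. First, $\Lc J^0$ is a combination of $\psi\varrho^{-3}\phi_1$ and $\psi\varrho^{-3}\phi_2$. Second, on each of the two sheets, $J^0$ is asymptotic to $(-1)^j(f_{\nu,j}\log r+k_{\nu,j})$.

Indeed, the first property defines a space of dimension four. An element with zero asymptotic data has compact support. Its image under $\Lc$ is then orthogonal to $\phi_1$ and $\phi_2$, hence zero, and so the element itself vanishes.

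Define $\tilde J$ on $P$ as
$$\tilde J=J^0-(-1)^i\frac{d_\nu}{|c_\nu|}\phi_3\quad\text{for }r\le\sqrt\e,\qquad\tilde J=(-1)^jJ_j\quad\text{for }r\ge2\sqrt\e,$$
with a cutoff interpolation in between. On the transition annuli the two expressions differ by $O_q(\sqrt\e)$, also after applying powers of $r\nabla$. Hence $\Lc\tilde J$ is an element of $\mathbf K$ plus an error $O_q(\e^2r^{-5})$, supported in $\sqrt\e\le r\le\frac18$. By lemma \ref{coercive},
\begin{equation}\label{almost}
\int\tilde J\,\Lc v\lesssim\e\,\|\Lc v\|_{L^2}\qquad\text{for all }v\in\mathbf H.
\end{equation}

The integral of $(\phi_3/|c_\nu|)^2$ over $\{r\le\sqrt\e\}$ is $2\pi\log(2\sqrt\e/|c_\nu|)$. This is exactly the renormalization used in $\|\cdot\|_*$, so $\|\tilde J\|^2_{L^2}=1+O_q(\sqrt\e)$.

By \eqref{almost} and the dimension count in lemma \ref{coercive}, the orthogonal projections onto $\{\tilde J:J\in\mathcal J\}$ and onto $(\Lc\mathbf H)^\perp$ differ by $O_q(\e)$. Finally, Green's formula on the full cylinders gives
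$$\int h\tilde J=\sum_{\nu,j}\langle\Delta J_j,\chi D_{\nu,j}\rangle+O_q(\e^3)=-2\pi\,\ell(J)+O_q(\e^3).$$
Since $\|h\|_{L^2}\lesssim\e$, the lemma follows from the definition of $E$.
\end{proof}

\section{Periodic Willmore immersions of small energy}\label{secper}
Write $E_q=E(p^0)$. This number does not depend on $\tau$.

\begin{theo}\label{periodic}
Let $q$ be as in theorem \ref{crit} and large. For every $\tau\in(0,\e]$ there exist $p$ and $\omega$, with $\|\omega\|\lesssim\e$, such that $\Phi_{p,\omega}$ is a Willmore immersion for the metric \eqref{ambient} and
$$\mathcal W(\Phi_{p,\omega})=(1+o(1))E_q$$
as $q\to\infty$, uniformly in $\tau$.
\end{theo}
\begin{proof}
\leavevmode
\step{1}{Solving modulo $\mathbf K$}
Lemmas \ref{expansion} and \ref{inverse} and the contraction principle give a unique small $\omega(p)$ with
$$v\perp\mathbf K,\qquad\mathcal E(p,\omega(p))\in\mathbf K.$$
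The orthogonality conditions on $v/\varrho$ do not depend on $p$. Differentiating the equation shows that $\omega(p)$ and its derivatives of any fixed order are $\lesssim\e$.

Moreover $\omega(p)=\omega_1+O_q(\e^2)$, where $\omega_1$ is given by lemma \ref{inverse} with $Y=-\Lc h$. The function $h+\Lc\hat\omega_1$ decays exponentially and its image under $\Lc$ lies in $\mathbf K$. It is therefore orthogonal to $\Lc\mathbf H$, which means that $\hat\omega_1$ is the minimizer in lemma \ref{energy}.

\step{2}{Choice of the configuration}
Let $\mathcal W(p)=\mathcal W(\Phi_{p,\omega(p)})$. We have $\langle\n,\partial_x\rangle\lesssim\e\varrho^{-1}e^{-|y|/q}$, so the term in $\tau^2$ in \eqref{calW} is $O_q(\e^4)$. Lemmas \ref{expansion} and \ref{energy} give
$$\mathcal W(p)=E(p)+O_q(\e^{5/2}).$$
The function $\varrho H$ and its $p$-derivatives are $\lesssim\e e^{-|y|/q}$, and $\tau\le\e$. So the derivatives of $\mathcal W(p)$ up to order three are $\lesssim\e^2$, as are those of $E$. Interpolating between $C^0$ and $C^3$ on the ball of radius $1/q$ about $p^0$, we obtain
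$$\|\e^{-2}(\mathcal W-E)\|_{C^2}\lesssim\e^{1/6}.$$

By theorem \ref{crit} and the inverse function theorem, the restriction of $\mathcal W$ to $\{\bar z=0\}$ has a critical point $p$ within $O_q(\e^{1/6})$ of $p^0$. Since $E_q\gtrsim\e^2$, the value there is $(1+o(1))E_q$. Adding a constant to $z$ moves the surface by an isometry, so $p$ is critical among all configurations.

\step{3}{Vanishing of the multipliers}
For any variation of $p$, with induced variation $\delta\Phi$ of $\Phi_{p,\omega(p)}$,
$$0=\delta\mathcal W=\int\mathcal E\,\langle\delta\Phi,\n\rangle\dv_{g_0}.$$
There are no boundary terms at infinity. Each would contain $H$, $\nabla H$ or $\langle\n,\partial_x\rangle$, which decay like $e^{-|y|/q}$, whereas $\delta\Phi$ grows at most like $e^{\tau|y|}$.

Take variations with $\delta z_\nu$, $\delta c_\nu$ and $\delta x_\nu$ of size $\e$. On the support of $\mathcal E\in\mathbf K$, we have
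$$\langle\delta\Phi,\n\rangle=\e\,(\phi+O_q(\e)),$$
where $\phi$ can be any bounded invariant combination of $\phi_1,\phi_2,\phi_3$ on the necks. The pairing of these variations with $\mathbf K$ is therefore an invertible diagonal matrix with entries $\asymp1$, up to $O_q(\e)$. Hence $\mathcal E=0$.
\end{proof}

\section{Concentration on a circle: proof of theorem \ref{main}}\label{secclosed}
\step{1}{Closing the period}
Given $\Lambda>20\pi$, set
$$N=\Big\lfloor\frac{\Lambda-20\pi}{E_q}\Big\rfloor,\qquad\tau=\frac{2\pi}{Nq}.$$
Since $E_q\lesssim\e^2$, we have $\tau\le\e$ for large $q$. Take the immersion of theorem \ref{periodic} and lift it to the cover $x\in\R/Nq\Z$. Then compose it with
$$\Psi(x,y,z)=\frac{(\cos\tau x,\ \sin\tau x,\ \sinh\tau y,\ \cosh\tau y\,\sinh\tau z)}{\cosh\tau y\,\cosh\tau z}\in\s^3.$$
The map $\Psi$ pulls the round metric back to $\tau^2(\cosh\tau y\cosh\tau z)^{-2}$ times \eqref{ambient}. We thus obtain a Willmore immersion into $\s^3$ of a connected orientable surface with ten ends. We may assume that $\s^2$ is the closure of $\Psi(\{z=0\})$ and that $\s^1=\Psi(\{y=z=0\})$.

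\step{2}{Closing the ends}
Each end is asymptotic to half of a totally geodesic cylinder, which $\Psi$ maps to a punctured cap of a round sphere. The first two coordinates of $\R^4$ give a chart $\zeta$ at the puncture, with $|\zeta|\asymp e^{-\tau|y|}$.

For fixed $q$, our immersion differs from this cap by
$$O(e^{-|y|/q})=O(|\zeta|^{N/2\pi}),$$
and each derivative in $\zeta$ costs a factor $C/(\tau|\zeta|)$. Since $N$ is large, the immersion extends across the puncture in $C^{4,1/2}$. It solves the Willmore equation there by continuity. By elliptic regularity it is smooth everywhere, after reparametrization.

We have obtained a Willmore immersion $\Phi_q$ of a closed connected orientable surface $\Sigma_q$, of genus $4Nq-4$.

\step{3}{The energy}
The ends are asymptotically cylindrical in the metric \eqref{ambient}. The Gauss--Bonnet formula on the lifted surface therefore gives $\int K\dv=2\pi(\chi(\Sigma_q)-10)$. Combining \eqref{W}, \eqref{calW} and the conformal invariance of $|\Ar|^2\dv$, we find
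$$W(\Phi_q)=20\pi+N\,\mathcal W(\Phi_{p,\omega})=20\pi+(1+o(1))NE_q\longrightarrow\Lambda.$$

\step{4}{The limit}
On the whole surface, $\tau|z|\lesssim\e$. Outside the regions $\{r\le\sqrt\e\}$, the tangent planes make an angle $\lesssim\sqrt\e$ with the level sets of $z$. The map $\Psi$ sends these level sets to spheres parallel to $\s^2$. So the five sheets are graphs over $\s^2$ minus small disks, with heights and slopes tending to zero.

These disks, and the regions $\{r\le\sqrt\e\}$, have total area $\lesssim N\tau^2\e$, which tends to zero. Hence $\Phi_q$ converges as a varifold to $\s^2$ with multiplicity $5$. Its area tends to $20\pi$, and by step 3,
$$\int_{\Sigma_q}H^2\dv\longrightarrow\Lambda-20\pi.$$

Outside a fixed neighborhood of $\s^1$ we have $\tau|y|\ge\delta$ for some $\delta>0$. There the $C^{4,1/2}$ distance from each sheet to its spherical cap is at most
$$C\tau^{-5}e^{-\delta(N/2\pi-5)},$$
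which tends to zero. The caps converge to hemispheres of $\s^2$. So the sheets converge in $C^{4,1/2}$, and then smoothly by elliptic regularity.

Every weak limit of the measures $(\Phi_q)_*(H^2\dv)$ is therefore carried by $\s^1$ and has mass $\Lambda-20\pi$. These measures are invariant under the rotation of angle $2\pi/N$ along $\s^1$, and $N\to\infty$. So the limit is uniform on $\s^1$. This proves theorem \ref{main}.\qed

\medskip
Corollary \ref{dense} follows from the first assertion of theorem \ref{main}.

For corollary \ref{noreg}, take $\Lambda=20\pi+\e_0/2$ and discard finitely many terms. Suppose $\int_{\Phi_k^{-1}(B)}|H_k|^p$ were bounded along a subsequence. By H\"older's inequality, the limit of $H_k^2\dv_k$ in $B$ would be absolutely continuous with respect to the area of $\s^2$. This contradicts the third assertion.

\appendix
\section{Appendix}
\subsection{The matrices $M_k$}
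\begin{lem}\label{det}
\leavevmode
\begin{enumerate}
\item The zeros of $\det M_k(a^*)$ in $[0,1]$ are simple. They are $0,1,\beta_0,1-\beta_0,k_1,1-k_1$, with $k_1\notin\mathbb Q(\sqrt5)$. Moreover $\ker M_{\beta_0}(a^*)=\R\one$.
\item On $(a^*+(a^*)^\perp)\times(\one+\one^\perp)$, the function $(a,v)\mapsto v\cdot M_{\beta_0}(a)v$ has a non-degenerate critical point at $(a^*,\one)$. Also $\one\cdot M_\beta(a^*)\one=4|a^*|^2\beta(\beta_0-\beta)$.
\end{enumerate}
\end{lem}
\begin{proof}
The products $a_i^*a_{i+1}^*$ are $\varphi,-1,\varphi$. On vectors $(v_1,v_2,\pm v_2,\pm v_1)$, the matrix $M_k(a^*)$ acts by
$$\begin{pmatrix}(1-\sigma^2)\varphi^2-\varphi&\sigma\varphi\\\sigma\varphi&2-\varphi-\sigma^2\mp\sigma\end{pmatrix}.$$
Using $\varphi^2=\varphi+1$, the determinant of this block is $T(\pm\sigma)$, where
$$T(\sigma)=\varphi^2(\sigma-1)(\sigma+\varphi^{-2})(\sigma^2+\varphi\sigma-\varphi^{-2}).$$
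The roots of $T$ are $1$, then $-\varphi^{-2}=1-2\beta_0\approx-0.382$, and finally
$$\tfrac12\big(-\varphi\pm\sqrt{9-3\varphi}\big)\approx0.209,\ -1.827.$$
The element $9-3\varphi$ of $\mathbb Q(\sqrt5)$ has norm $45$, so it is not a square. This gives the list of zeros. By \eqref{eigen}, $M_{\beta_0}(a^*)\one=0$, and the kernel is a line because the zero is simple.

For the second assertion, put $\xi_i=a_iv_i$. Then \eqref{M} gives
$$v\cdot M_\beta(a)v=4\beta\Big((1-\beta)\sum\xi_i^2-\sum\xi_i\xi_{i+1}\Big)-\sum a_ia_{i+1}(v_i-v_{i+1})^2.$$
Together with \eqref{eigen}, this gives the value at $(a^*,\one)$.

For $\beta=\beta_0$, the quadratic form in parentheses has eigenvalues $\gamma-\cos\frac{j\pi}5$, $1\le j\le4$, and kernel $\R a^*$. The quadratic form $\sum a_i^*a_{i+1}^*(v_i-v_{i+1})^2$ has kernel $\R\one$. Using $(\xi,v)$ as coordinates, we see that $(a^*,\one)$ is a critical point. The kernel of the Hessian is $\{\delta a\in\R a^*,\ \delta v\in\R\one\}$, and our slice is complementary to it.
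\end{proof}

\subsection{Expansion of $U$ at the lattice}
On the real line, $G'(x)=\sum_{n\in\Z}(x+nq)^{-1}$, summed symmetrically. The Taylor coefficients of $U$ that involve $u$ can therefore be computed on the infinite lattice. The pair potential there is
$$-\alpha_\mu\cdot\alpha_\nu\,a_{i(\mu)}a_{i(\nu)}(1+\eta_\mu)(1+\eta_\nu)\log|d+u_\mu-u_\nu|,\qquad d=x^0_\mu-x_\nu^0.$$

\begin{lem}\label{quad}
For $k\in(0,1)\cap\frac1q\Z$, the $uu$ block of $\nabla^2U(0)$ acts on $u_\nu=v_i\exp(2\pi\sqrt{-1}\,kx^0_\nu)$ by $\pi^2M_k(a)$. For $u_\nu=v_i\sin2\pi\beta x_\nu^0$ and $\eta_\nu=\theta_i\cos2\pi\beta x_\nu^0$, the quadratic part of $U$ is
$$\frac{\pi^2}4\,v\cdot M_\beta(a)v+\sum r_i\theta_i+\frac L2\sum a_i^2\theta_i^2+O(q)|\theta|^2,$$
where $r_i=\frac\pi2a_i\big(a_{i-1}v_{i-1}+a_{i+1}v_{i+1}-2(1-2\beta)a_iv_i\big)$.
\end{lem}
\begin{proof}
At $\eta=0$ and to first order in $u$, the $u_\nu$ and $\eta_\nu$ components of $\nabla U$ are
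$$\sum_\mu\alpha_\mu\cdot\alpha_\nu\,a_{i(\mu)}a_{i(\nu)}\frac{u_\nu-u_\mu}{d^2}\qquad\text{and}\qquad\sum_\mu\alpha_\mu\cdot\alpha_\nu\,a_{i(\mu)}a_{i(\nu)}\frac{u_\nu-u_\mu}d.$$
Within a row, $\alpha_\mu\cdot\alpha_\nu=2$ and $d\in\Z\setminus\{0\}$. Between adjacent rows, $\alpha_\mu\cdot\alpha_\nu=-1$ and $d\in\Z+\frac12$. Now insert the Fourier series, valid for $0<k<1$,
\begin{equation}\label{sums}
\begin{aligned}
\sum_{\Z\setminus\{0\}}\frac{1-\cos2\pi kd}{d^2}&=2\pi^2k(1-k),&\sum_{\Z+\frac12}\frac{\cos2\pi kd}{d^2}&=\pi^2(1-2k),\\
\sum_{\Z\setminus\{0\}}\frac{\sin2\pi kd}d&=\pi(1-2k),&\sum_{\Z+\frac12}\frac{\sin2\pi kd}d&=\pi,
\end{aligned}
\end{equation}
together with $\sum_{\Z+1/2}d^{-2}=\pi^2$. This gives the terms involving $u$. The $\eta\eta$ term comes from \eqref{boundU}.
\end{proof}

\begin{lem}\label{quartic}
As $q\to\infty$, the coefficient $F_4$ in \eqref{F} converges to a negative constant, uniformly for $|a-a^*|\le q^{-3/2}$ and $|L-L_1|<L_1/2$.
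\end{lem}
\begin{proof}
Let $U_3$ and $U_4$ be the cubic and quartic parts of $U$, and let $X_1=X_\beta+Z_1$. Then
$$F_4=U_4(X_1)-\tfrac12\big\langle\mathcal N^{-1}\Pi\nabla U_3(X_1),\Pi\nabla U_3(X_1)\big\rangle.$$
The vector $\nabla U_3(X_1)$ has frequency $2\beta$, since the frequency $0$ is absent from $\mathcal X$. By lemma \ref{det}, $M_{2\beta_0-1}(a^*)$ is invertible. So at this frequency $\mathcal N^{-1}$ is bounded, and its blocks involving $\eta$ are $O^*(q^{-2})$. To find the limit of $F_4$, we may therefore set $\eta=0$, $Z_1=0$, $a=a^*$ and $\beta=\beta_0$.

For $d\in\frac12\Z$, let $w_d=1$ if $d$ is an integer and $w_d=-\gamma$ otherwise. Suppose that $u_\nu=u(x_\nu^0)$ for a single function $u$. By \eqref{eigen}, the $u_\nu$ component of $\nabla U$ is
$$2(a_i^*)^2\sum_{d\ne0}\frac{w_d}{d+u(x_\nu^0+d)-u(x_\nu^0)}.$$
Apart from the factor $(a_i^*)^2$, this does not depend on the row. The second order correction is thus again given by a single function, and we may take
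$$u=B\sin2\pi\beta_0x+B_2\sin4\pi\beta_0x,\qquad B_2=O(B^2).$$
Expand the logarithms and average in $x$. Up to order four in $B$,
$$U=2|a^*|^2\Big(S_2B_2^2-2S_3B^2B_2+\frac32S_4B^4\Big),$$
where, with $\vartheta=\pi\beta_0d$,
$$S_2=\sum_{d>0}w_d\frac{\sin^22\vartheta}{d^2},\qquad S_3=\sum_{d>0}w_d\frac{\sin^2\vartheta\,\sin2\vartheta}{d^3},\qquad S_4=\sum_{d>0}w_d\frac{\sin^4\vartheta}{d^4}.$$
Eliminating $B_2$ gives
$$\lim F_4=2|a^*|^2\Big(\frac32S_4-\frac{S_3^2}{S_2}\Big).$$

For $d\in\frac12\Z$ we have $\sin^22\vartheta=\sin^22\pi\gamma d$. So \eqref{sums} with $k=2\gamma$ gives $S_2=\pi^2\gamma(1-3\gamma)$, which is positive since $0<\gamma<\frac13$.

In $S_4$, the positive terms add up to at most $\sum_{n\ge1}n^{-4}<1.1$. Since $\gamma>0.3$ and $\frac23<\beta_0<1$, the term $d=\frac12$ is
$$-16\gamma\sin^4\frac{\pi\beta_0}2<-9\gamma<-2.7.$$
Thus $S_4<0$, and $\lim F_4<0$.
\end{proof}

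\end{document}
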